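\documentclass[reqno,oneside,11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label=\rm{(\roman*)}}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\kk}{\mathbf k}
\newcommand{\KK}{\mathbf K}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
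\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\asdim}{asdim}

\title[Finite asymptotic dimension for polynomial automorphisms]{Finite asymptotic dimension for the group of all polynomial automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over a field of characteristic zero, we prove that the full group $\Aut(\A^n)$, with the distance given by the logarithm of the degree, has finite asymptotic dimension for every $n$. The same holds for the automorphism group of any algebraic variety. As an application, a finitely generated group of automorphisms of an affine variety has finite asymptotic dimension if and only if its free abelian subgroups have bounded rank, and it always has finite decomposition complexity.
\end{abstract}

\maketitle

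\section{Introduction}

Let $k$ be an algebraically closed field of characteristic zero. The degree of a polynomial automorphism $g=(g_1,\dots,g_n)$ of the affine space $\A^n$ is the largest of the degrees of the $g_i$, and the formula
\[
d(g,h)=\log\max\{\deg(g^{-1}h),\deg(h^{-1}g)\}
\]
defines a left invariant pseudo-distance on the group $\Aut(\A^n)$. The automorphism group of any variety $U$ carries a similar pseudo-distance, well defined up to a bounded error (Section~\ref{sec:distance}).

We study the large scale geometry of these groups. Given $r>0$, call two points of a pseudo-metric space \emph{adjacent} if they are at distance at most $r$. Following Gromov, the space has \emph{asymptotic dimension} at most $N$ if, for every $r$, it can be coloured with $N+1$ colours so that the monochromatic connected components have uniformly bounded diameter. Euclidean buildings and symmetric spaces of non-compact type have finite asymptotic dimension, and this is the source of several general theorems on linear groups \cite{GTY1,GTY2}.

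For $n=2$ the picture is classical. By the theorem of Jung and van der Kulk, $\Aut(\A^2)$ is an amalgamated product, and the degree is multiplicative along reduced words. So $d$ is induced by the distance of a metric tree, and two colours suffice: one colours alternately the thick annuli around a base point. In higher dimension, Lamy and Przytycki \cite{LP} constructed a space of valuations of dimension $n-1$, modelled on the Bruhat--Tits building of $\SL_n$, for the subgroup of tame automorphisms. For $n=3$ they proved that it is $\mathrm{CAT}(0)$, and deduced the linearisability of finite subgroups, and later the Tits alternative \cite{LP2}. The long term goal stated in \cite{LP} is to understand the whole group $\Aut(\A^n)$. There the construction gives a disconnected space, and no presentation is available to replace the amalgam.

In this paper we show that one feature of buildings, finite dimensionality at large scale, holds for the whole group in every dimension. We view each automorphism as a polarised model of the function field, and we colour these models in several rounds. The first round imitates the annuli, with the distance to the base point replaced by the vector of all intermediate degrees. The components are no longer bounded, but an exchange inequality between intersection numbers shows that degrees grow subexponentially along them (Proposition~\ref{pro:growth}). This allows us to average polarisations. In the second round we use adjoint divisors to attach to each component either a common fibration, or a common model of bounded Picard number (Proposition~\ref{pro:dichotomy}). This rests on Birkar's boundedness theorems, and is the main reason for the assumption on the characteristic. In the first case the dimension drops. In the second case what remains is measured by a symmetric space and finitely many genuine buildings (Lemma~\ref{lem:linear} and Proposition~\ref{pro:building}). By induction we obtain (see Section~\ref{sec:main}):

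\begin{maintheorem}\label{thm:main}
For every $n$, the space $(\Aut(\A^n),d)$ has finite asymptotic dimension. More generally, so does $(\Aut(U),d)$ for every irreducible variety $U$ over $k$.
\end{maintheorem}

We then pass to countable groups, equipped as usual with a proper left invariant distance.

\begin{maincorollary}\label{cor:rank}
Let $R$ be an integral domain of characteristic zero which is finitely generated as a ring. There is an integer $N(R)$ such that every subgroup $\Gamma\subset\Aut(R)$ containing no copy of $\Z^{a+1}$ satisfies
\[
\asdim\Gamma\le N(R)+a(a+1)/2 .
\]
In particular, a finitely generated group of automorphisms of an affine variety over $k$ has finite asymptotic dimension if and only if its free abelian subgroups have bounded rank.
\end{maincorollary}

\begin{maincorollary}\label{cor:fdc}
Every countable group of automorphisms of an affine variety over $k$ has finite decomposition complexity.
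\end{maincorollary}

The closest earlier results concern linear groups. Alperin and Shalen \cite{AS} gave a criterion of the same shape as Corollary~\ref{cor:rank} for the finiteness of their virtual cohomological dimension. Guentner, Tessera and Yu \cite{GTY1,GTY2} introduced finite decomposition complexity, established it for countable linear groups, and showed that it implies the stable Borel conjecture. Corollary~\ref{cor:rank} covers finitely generated linear groups $\Lambda$ in characteristic zero, which act on $\GL_m$ by translations. It also covers their automorphism groups: a finite index subgroup of $\Aut(\Lambda)$ acts faithfully on any irreducible component of $\mathrm{Hom}(\Lambda,\GL_m)$ that contains a faithful representation. In this direction, one may compare with the finite asymptotic dimension of mapping class groups \cite{BBF} and with the boundary amenability of $\mathrm{Out}(F_n)$ \cite{BGH}, which rely on the particular geometry of these groups.

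Theorem~\ref{thm:main} does not extend to the Cremona group. Indeed the birational maps $(x,y)\mapsto(x,y\prod_{i=1}^l(x-i)^{a_i})$ give a coarse embedding of $\Z^l$ for every $l$. Our bound on the dimension is not explicit, and we do not know whether $(\Aut(\A^n),d)$ has asymptotic dimension exactly $n-1$, as the space of \cite{LP} suggests.

Several tools come from elsewhere. We compare degrees through Siu's inequality, as in \cite{Dang}. The use of the boundedness of Fano varieties for groups of birational maps goes back to Prokhorov and Shramov \cite{PS}, and the description of a model by its set of divisors is the point of view of \cite{CC}. The induction in Section~\ref{sec:small} adapts Birkar's approach to the boundedness of rationally connected Calabi--Yau pairs \cite{Bi4} to pairs which are only close to being Calabi--Yau.

\section{Heights}

A \emph{class} is a numerical class of $\Q$-Cartier divisors on a projective model of a function field, identified with its pull-backs to higher models. We write $A\le B$ if $B-A$ is pseudo-effective. A tuple of rational functions defines a map to a projective space, hence a base point free class. We often use Siu's inequality \cite[Theorem 2.2.15]{Laz}: in dimension $e$, if $A$ is nef and $B$ is nef and big, then
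\[
A\le e\,\frac{A\cdot B^{e-1}}{B^e}\,B .
\]
For a normal variety $V$, we denote by $\Div V$ the set of its prime divisors, seen as valuations of the function field.

\subsection{Distance}\label{sec:distance}

Let $U$ be a variety of dimension $n$, which we may replace by its smooth locus. Put $G=\Aut(U)$ and $K=k(U)$. Fix a smooth projective model $X_1$ of $K$ with $\Div U\subset\Div X_1$, and a very ample class $H_1$ on it. For $g\in G$, let $(X_g,H_g)$ be the image of $(X_1,H_1)$ under the action of $g$ on $K$. Then $\Div U\subset\Div X_g$, and the complement has a finite cardinality $m$ independent of $g$. We put
\[
\deg_gE=E\cdot H_g^{n-1},\qquad
\hgt_g(a)=\sum_{E\in\Div X_g}\max(0,-\ord_Ea)\,\deg_gE\quad(a\in K),
\]
and we extend $\hgt_g$ to an algebraic closure $\overline K$ as the normalised Weil height. A \emph{place over $E$} is an extension of $\ord_E$ to $\overline K$. Define
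\[
d(g,h)=\sup_{a\in K\smallsetminus k}\ \bigl|\log\bigl(\hgt_g(a)/\hgt_h(a)\bigr)\bigr| .
\]
The supremum is the same over $\overline K\smallsetminus k$, as one sees from minimal polynomials. By Siu's inequality, $d(g,h)$ differs by a bounded amount from $\log\max(H_g\cdot H_h^{n-1},H_h\cdot H_g^{n-1})$. For $U=\A^n$ and $X_1=\PP^n$ it is exactly the distance of the introduction.

\begin{lemma}\label{lem:heights}
Let $x_1,\dots,x_s\in\overline K$ be algebraically independent over $k$. Assume that their degrees over $K$, and their heights $\hgt_g$ and $\hgt_h$, are at most $C$. Then $\hgt_h\le C'\hgt_g$ on the algebraic closure of $k(x_1,\dots,x_s)$, where $C'$ depends only on $C$ and $n$.
\end{lemma}

\begin{proof}
Write $[a]$ for the class of a function $a$, and put $M=\sum[x_i]$. If $a$ is algebraic over $k(x)$, Siu's inequality on a model of $k(x,a)$ gives $[a]\le s\lambda M$, with $\lambda=([a]\cdot M^{s-1})/M^s$. Pull back to a model of $K(x,a)$, and divide intersection numbers by $[K(x,a):K]$. Then $\hgt_g(a)=[a]\cdot H_g^{n-1}$, and by the projection formula
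\[
\lambda=\frac{[a]\cdot M^{s-1}\cdot H_g^{n-s}}{M^s\cdot H_g^{n-s}} .
\]
The denominator can be computed on a model of $K(x)$, so it is at least $C^{-s}$. By Siu's inequality $M\le nsC\,H_g$, so the numerator is at most $(nsC)^{s-1}\hgt_g(a)$. Finally $\hgt_h(a)\le s\lambda\sum\hgt_h(x_i)$.
\end{proof}

\subsection{Colourings}

We fix the scale $r>0$ until the end of the proof of Theorem~\ref{thm:main}, so that $G$ becomes a graph. A quantity is \emph{bounded} if it is at most a constant depending only on $(U,X_1,H_1)$, on $r$, and on the bounds in the hypotheses. Outside Section~\ref{sec:small}, such constants are denoted by $C$. Each statement will be applied a number of times that depends only on $n$.

Let $Q\subset G$ be connected. We say that a property holds \emph{after colouring} if $Q$ can be coloured so that each monochromatic component has this property, with a number of colours that depends only on $(U,X_1,H_1)$. The point is that this number depends neither on $r$ nor on the constants $C$. For instance, take a map from $Q$ to a fixed space of finite asymptotic dimension, which sends adjacent points at bounded distance. After colouring, its image has bounded diameter.

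A tuple of elements of $\overline K$ is \emph{$g$-bounded} if its length, and the degrees over $K$ and heights $\hgt_g$ of its entries, are bounded. It is then $h$-bounded for all $h$ at bounded distance from $g$. A \emph{subfield} of $K$ will always contain $k$ and be algebraically closed in $K$. A subfield $F$ is \emph{$g$-bounded} if $\overline F$ has a $g$-bounded transcendence basis. Using the coefficients of minimal polynomials, one can choose this basis in $F$.

We say that $Q$ is \emph{narrow over $F$} if a single transcendence basis of $\overline F$ is $g$-bounded for all $g\in Q$. By Lemma~\ref{lem:heights}, we then have $\hgt_h\le C\hgt_g$ on $\overline F$ for all $g,h\in Q$. In particular, a set which is narrow over $K$ has bounded diameter.

\subsection{Bounded families}

A \emph{free curve} on a normal projective variety $Y$ is a non-constant morphism $\ell\colon\PP^1\to Y_{\rm reg}$ with $\ell^*T_Y$ nef. We recall some facts from \cite[II.3, IV.3, IV.4]{Kol}. We have $-K_Y\cdot\ell\ge2$, pseudo-effective classes have non-negative degree on $\ell$, and a general deformation of $\ell$ avoids any given closed subset of codimension $2$. A general member of a covering family of rational curves in $Y_{\rm reg}$ is free. We say that a rational function is \emph{constant along $\ell$} if it is constant on a general deformation of $\ell$. The functions which are constant along all members of a set of free curves form the function field of a quotient of $Y$. The general fibres of this quotient are swept out by chains of such deformations, and are rationally connected.

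We now introduce the setting of Sections~\ref{sec:growth}, \ref{sec:dichotomy} and \ref{sec:buildings}. We are given a connected set $Q\subset G$, and two subfields $F\subsetneq F'$ which are $g$-bounded for every $g\in Q$. We put
\[
\kk=\overline F,\qquad \KK=F'\kk,\qquad e=\operatorname{trdeg}(\KK/\kk),
\]
and we assume that $F'/F$ is \emph{rationally connected}, in the sense that the models of $\KK/\kk$ are.

\begin{lemma}\label{lem:family}
Let $g\in Q$. The field $F'$ is generated over $k$ by a $g$-bounded tuple. Moreover, given a bounded number of $g$-bounded tuples in $F'$, there is a smooth embedded projective model $Y$ of $\KK/\kk$ on which they define morphisms, and such that:
\begin{enumerate}
\item $Y$ and the classes of the given tuples have bounded degree, and $Y$ contains a free curve of bounded degree;
\item each non-empty complete linear system of bounded degree on $Y$ has a basis whose ratios are $g$-bounded;
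\item for each set of free curves of bounded degree on $Y$, the field of functions constant along them has a $g$-bounded transcendence basis over $\kk$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $g=1$. The given tuples, and the transcendence bases of $F$ and $F'$, are then parametrised by points of a scheme $T$ of finite type over $k$. By Noetherian induction, we may assume that $T$ is irreducible and that the parameters satisfying the hypotheses are dense, and it suffices to treat those in a dense open subset.

Take Stein factorisations and a resolution over the geometric generic point of $T$, and spread them out. After a generically finite base change, we get generators of $F'$ depending algebraically on $t\in T$. We also get a smooth projective family $\mathcal Y\to\mathcal B$ over $T$, where $\mathcal B_t$ is a model of $F$, and $Y$ is the fibre over the geometric generic point of $\mathcal B_t$. All fibres are rationally connected, by deformation invariance. We are free to shrink $\mathcal B$ or to replace it by a generically finite cover, since this only discards a proper closed subset of $T$. Any fixed rational function on the resulting $\mathcal Y$ specialises to elements of $\overline K$ of bounded degree and height.

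A free curve of the geometric generic fibre spreads out, which gives (i). For (ii), since $H^1(Y,\mathcal O_Y)=0$, complete linear systems are the connected components of the Hilbert scheme of divisors. In bounded degree the relative Hilbert scheme is of finite type over $\mathcal B$. So we may assume that its components restrict to the components in each fibre, and spread out a basis for each of them. For (iii), argue in the same way with the irreducible components of the space of free curves of bounded degree. The quotient only depends on a set of such components. There are finitely many such sets, and each quotient, being defined by chains of at most $e$ curves, spreads out.
\end{proof}

For each $g\in Q$ we choose a $g$-bounded tuple generating $F'$, and we denote by $L_g$ its class on the models of $\KK/\kk$. It is big and base point free. By Lemma~\ref{lem:family}(i) and Siu's inequality, we have $1\le L_g^e\le C$, and $L_h\le CL_g$ if $g,h$ are adjacent. Likewise, if $L_g$ is among the classes given in the lemma, then the hyperplane class of $Y$ lies between $C^{-1}L_g$ and $CL_g$.

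\section{Mixed degrees}\label{sec:growth}

\subsection{Subexponential growth}

The next inequality is a form of the approximate exchange property of Lorentzian polynomials, see \cite{ALOVV,BRS}. We give a direct proof.

\begin{lemma}\label{lem:exchange}
If $A,B,M$ are nef and big classes in dimension $i\ge2$, then
\[
(A\cdot B^{i-1})\,M\le 2^{i-1}\bigl((M\cdot B^{i-1})\,A+(M\cdot A\cdot B^{i-2})\,B\bigr).
\]
\end{lemma}

\begin{proof}
Put $s=(M\cdot B^{i-1})/(M\cdot A\cdot B^{i-2})$ and $D=sA+B$. By the Khovanskii--Teissier inequalities, the sequence $s^j\,M\cdot A^j\cdot B^{i-1-j}$ is log-concave. Its first two terms are equal, so it is non-increasing, and $M\cdot D^{i-1}\le2^{i-1}M\cdot B^{i-1}$. On the other hand $D^i\ge is\,A\cdot B^{i-1}$. It remains to apply Siu's inequality to $M$ and $D$.
\end{proof}

We denote by $|g,h|$ the path distance in the graph $Q$.

\begin{proposition}\label{pro:growth}
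After colouring, we have $L_h\le\exp\bigl(C(1+\log|g,h|)^{e-1}\bigr)L_g$ for all distinct $g,h\in Q$.
\end{proposition}

\begin{proof}
Let $M$ be one of the classes $L_g$, and consider the map
\[
g\longmapsto\bigl(\log L_g^i\cdot M^{e-i}\bigr)_{1\le i\le e}\in\R^e .
\]
It sends adjacent points at bounded distance. So after colouring there are numbers $b_i$ such that $C^{-1}b_i\le L_g^i\cdot M^{e-i}\le Cb_i$ for all $g\in Q$. Put
\[
u_i(g,h)=L_h\cdot L_g^{i-1}\cdot M^{e-i}/b_i,\qquad
\bar u_i(j)=\sup\{u_i(g,h);\ |g,h|\le2^j\}.
\]
The numbers $\bar u_1(j)$ and $\bar u_i(0)$ are bounded. For $i\ge2$ and $g,h,x\in Q$, apply Lemma~\ref{lem:exchange} to $L_h,L_g,M$ on the intersection of $e-i$ general members of $|M|$, and intersect with $L_x^{i-1}$. Dividing by $b_ib_{i-1}$, we get
\[
u_i(g,h)\le C\bigl(u_i(x,h)+u_{i-1}(g,h)\,u_i(x,g)\bigr).
\]
Taking for $x$ a midpoint of $g$ and $h$ gives $\bar u_i(j+1)\le C(1+\bar u_{i-1}(j+1))\,\bar u_i(j)$. By induction on $i$, we obtain $\log\bar u_i(j)\le C(1+j)^{i-1}$. We conclude with the case $i=e$ and Siu's inequality.
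\end{proof}

\subsection{Models with the same divisors}

The following lemma applies to any function field over an algebraically closed field of characteristic zero. We still denote its dimension by $e$.

\begin{lemma}\label{lem:linear}
For each $g\in Q$, let $V_g$ be a $\Q$-factorial projective model and $A_g$ a big base point free Cartier class on $V_g$, with $A_g^e\le C$. Assume that $\Div V_g$ does not depend on $g$, and that $A_h\le CA_g$ for $g,h$ adjacent. Then $Q$ can be coloured so that $A_h\le CA_g$ for all $g,h$ in a same component, with a number of colours that depends only on the Picard number $\rho$ of the $V_g$.
\end{lemma}

\begin{proof}
Strict transforms identify the spaces $N^1(V_g)_\R$. They also identify the closed convex cones $\mathcal M$ spanned by the linear systems without fixed component. Put $\lambda_g(x)=x\cdot A_g^{e-1}$, computed on $V_g$. If $x$ is the class of such a system, and $\tilde x$ is the nef class of its moving part on a resolution, then $\lambda_g(x)=\tilde x\cdot A_g^{e-1}$. Hence $\lambda_h\le C\lambda_g$ on $\mathcal M$ for $g,h$ adjacent. Comparing in the same way $A_g$ with an ample class, we see that $\lambda_g$ is positive on $\mathcal M\smallsetminus\{0\}$. So
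\[
\|x\|_g=\inf\{\lambda_g(x^++x^-);\ x=x^+-x^-,\ x^\pm\in\mathcal M\}
\]
is a norm, equal to $\lambda_g$ on $\mathcal M$, and adjacent points give norms with bounded ratios.

By John's theorem, the space of norms on $\R^\rho$, with the distance given by the logarithm of the largest ratio, is quasi-isometric to $\GL_\rho(\R)/\mathrm O(\rho)$. It has finite asymptotic dimension \cite{BD3}. So we can colour $Q$ in such a way that all norms in a component have bounded ratios. Then $A_h\cdot A_g^{e-1}=\|A_h\|_g\le C\|A_h\|_h=CA_h^e$, and Siu's inequality applies.
\end{proof}

\section{Small adjoint divisors}\label{sec:small}

In this section we work over an arbitrary algebraically closed field $\kk$ of characteristic zero. \emph{All constants depend only on the numerical data in the statements, and the scale $r$ plays no role.}

\subsection{Boundedness theorems}

Boundaries have rational coefficients. We denote by $a(v;X,B)$ the log discrepancy of a divisorial valuation $v$. It is extended by homogeneity, and vanishes on the trivial valuation. A \emph{birational contraction} $X\dashrightarrow X'$ is a birational map with $\Div X'\subset\Div X$, and a prime indicates the push-forward of a divisor. For $A$ ample, put
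\[
|D|_A=\inf\{s>0;\ sA+D\text{ and }sA-D\text{ are nef}\}.
\]

An \emph{$(e,c,\eps)$-fibration} consists of a projective $\eps$-lc pair $(X,B)$ of dimension $e$, a contraction $f\colon X\to Z$ and a very ample divisor $A_Z$ on $Z$, subject to the following conditions: $A_Z^{\dim Z}\le c$, the divisor $-K_X$ is big over $Z$, and $K_X+B\sim_\Q f^*D$ with $A_Z-D$ ample. The map $f$ may be constant or birational.

\begin{theorem}[Birkar]\label{thm:birkar}
Given $e,c$ and $0<\eps\le\frac12$, there is a constant $C$ with the following properties.
\begin{enumerate}
\item In an $(e,c,\eps)$-fibration with $X$ $\Q$-factorial, the Picard number of $X$ is at most $C$, and there is a very ample divisor $A$ on $X$ with $A^e\le C$, $|K_X|_A\le1$ and $|f^*A_Z|_A\le1$.
\item Let $(X,B)$ be projective and $\eps$-lc of dimension $e$, and let $A$ be very ample with $A^e\le c$ and $|K_X+B|_A\le c$. Then $v(M)\le C\,|M|_A\,a(v;X,B)$ for every effective $\Q$-Cartier divisor $M$ and every divisorial valuation $v$.
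\item Let $(X,B)$ be $\eps$-lc of dimension $e$, and let $X\to Z$ be a contraction over which $-K_X$ is big and $K_X+B\sim_\Q0$. Then the discriminant divisors of the canonical bundle formula, on all birational models over $Z$, have coefficients at most $1-1/C$.
\end{enumerate}
\end{theorem}

Assertion (i) follows from \cite[Theorems 1.2 and 1.3]{Bi3}, applied after adding to $B$ half of the pull-back of a general member of $|A_Z|$, and from the bound on Cartier indices in bounded families \cite[Lemma 2.24]{Bi1}. Assertion (ii) is \cite[Theorem 1.4]{Bi3} for the identity map, and (iii) is \cite[Theorem 1.1]{Bi4}.

\begin{lemma}\label{lem:adjunction}
Let $(V,\Theta)$ be a projective $\Q$-factorial $\eps$-lc pair of dimension $e$ with $\Theta$ big, and let $f\colon V\to Z$ be a contraction over which $K_V+\Theta\sim_\Q0$. There is a big boundary $\Delta_Z$ such that $K_V+\Theta\sim_\Q f^*(K_Z+\Delta_Z)$, the pair $(Z,\Delta_Z)$ is $\eps'$-lc for some $\eps'=\eps'(e,\eps)>0$, and
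\[
a(v|_Z;Z,\Delta_Z)\le\tfrac32\,a(v;V,\Theta)\quad\text{for all divisorial }v.
\]
\end{lemma}

\begin{proof}
Write $\Theta\sim_\Q D+f^*A$ with $D\ge0$ and $A$ an ample $\Q$-divisor. For $\eta>0$ small, the log discrepancies of $\Theta^\flat=(1-\eta)\Theta+\eta D$ are between $\frac12$ and $\frac32$ times those of $\Theta$. Apply the canonical bundle formula to $(V,\Theta^\flat)$. On a high resolution $\mu\colon\tilde Z\to Z$ we get a discriminant $B$ and a nef moduli part $M$. The log discrepancies of $(\tilde Z,B)$ are at least $1/C$ by Theorem~\ref{thm:birkar}(iii). The definition of $B$ by log canonical thresholds gives $a(v|_Z;\tilde Z,B)\le a(v;V,\Theta^\flat)$. Since $M+\eta\mu^*A$ is nef and big, it is $\Q$-linearly equivalent to some $N\ge0$ with $a(\,\cdot\,;\tilde Z,B+N)\ge\frac12a(\,\cdot\,;\tilde Z,B)$. Take $\Delta_Z=\mu_*(B+N)$.
\end{proof}

\subsection{Small pairs}

We say that a projective pair $(X,\Delta)$ is \emph{$\beta$-small} if $K_X+\Delta$ is pseudo-effective, and if the only functions that are constant along all free curves $\ell$ with $(K_X+\Delta)\cdot\ell\le\beta$ are the elements of $\kk$.

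\begin{proposition}\label{pro:small}
Given $e$ and $0<\eps\le\frac12$, there is $c\ge1$ with the following property. Let $(X,\Delta)$ be an $\eps$-lc pair of dimension $e$ with $\Delta$ big, which is $\beta$-small for some $0<\beta\le1/c$. Then there are a birational contraction $X\dashrightarrow X'$ to a $\Q$-factorial projective variety, and a very ample divisor $A$ on $X'$, such that
\[
A^e\le c,\quad |K_{X'}|_A\le1,\quad |K_{X'}+\Delta'|_A\le c\beta,\quad
a(\,\cdot\,;X',\Delta')\ge\tfrac12\,a(\,\cdot\,;X,\Delta).
\]
\end{proposition}

\begin{proof}
We argue by induction on $e$, the case $e=0$ being empty. Constants $C$ depend on $e$ and $\eps$, and $\beta$ is assumed to be small in terms of them. All minimal models below exist and are good by \cite{BCHM}, because the boundaries are big. After a small modification, $X$ is $\Q$-factorial.

\emph{Step 1: a fibration.} Let $t$ be the least non-negative number such that $K_X+t\Delta$ is pseudo-effective. A free curve $\ell$ with $(K_X+\Delta)\cdot\ell\le\beta$ satisfies $(1-t)\Delta\cdot\ell\le\beta$ and $t\Delta\cdot\ell\ge2$. So $1-t\le\beta/2$. By \cite[Corollary 1.1.5]{BCHM}, $t$ is rational. The divisor $K_X+t\Delta$ is not big, so its ample model $Z_0$ has dimension less than $e$.

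Only finitely many prime divisors of $X$ have an image of codimension at least $2$ in $Z_0$, and they restrict to divisorial valuations of $\kk(Z_0)$. Extracting these, we get a resolution $Z_1\to Z_0$ on which every prime divisor of $X$ has an image of codimension at most $1$. Let $p\colon W\to X$ be a log resolution which maps to $Z_1$, let $E$ be its reduced exceptional divisor, and put $\Theta=t\,p_*^{-1}\Delta+(1-\frac\eps2)E$. Then $\Theta$ is big, $(W,\Theta)$ is $\frac\eps2$-lc, and
\begin{equation}\label{eq:boost}
K_W+\Theta=p^*(K_X+t\Delta)+\tfrac\eps2E+(\text{an effective exceptional divisor}).
\end{equation}
In particular $K_W+\Theta$ has Kodaira dimension zero over $Z_1$. Let $(V,\Theta_V)$ be a minimal model of $(W,\Theta)$ over $Z_1$, and let $f\colon V\to Z$ be its ample model over $Z_1$. The morphism $Z\to Z_1$ is birational. Let $\Delta_Z$ be given by Lemma~\ref{lem:adjunction}.

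\emph{Step 2: the base is $\beta$-small.} The divisor $K_Z+\Delta_Z$ is pseudo-effective. A non-constant function on $Z$ is non-constant along some free curve $\ell$ of $X$ with $(K_X+\Delta)\cdot\ell\le\beta$. Replace $\ell$ by a general deformation. It avoids $p(E)$ and, by the choice of $Z_1$, its image $\ell_Z$ in $Z$ avoids the singular locus. So $\ell_Z$ is free. On a common resolution, $K_W+\Theta$ exceeds $K_V+\Theta_V$ by an effective divisor. Therefore
\[
(K_Z+\Delta_Z)\cdot\ell_Z\le(K_W+\Theta)\cdot\ell=(K_X+t\Delta)\cdot\ell\le\beta .
\]
The induction hypothesis now gives $Z\dashrightarrow Z'$, with a very ample divisor $A_{Z'}$.

\emph{Step 3: a model over $Z'$.} The map $Z'\dashrightarrow Z$ is an open embedding on an open set $Z^\circ$ whose complement has codimension at least $2$. Take a high log resolution $\pi\colon\tilde V\to V$ with a morphism $\psi\colon\tilde V\to Z'$. With compatible canonical divisors, define $\Psi$ by
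\[
K_{\tilde V}+\Psi=\pi^*(K_V+\Theta_V)-\pi^*f^*(K_Z+\Delta_Z)+\psi^*(K_{Z'}+\Delta_{Z}').
\]
Then $K_{\tilde V}+\Psi\sim_\Q\psi^*(K_{Z'}+\Delta_Z')$, and for every divisorial $v$
\begin{align*}
a(v;\tilde V,\Psi)&=a(v;V,\Theta_V)-a(v|_Z;Z,\Delta_Z)+a(v|_Z;Z',\Delta_Z')\\
&\ge a(v;V,\Theta_V)-\tfrac12a(v|_Z;Z,\Delta_Z)\ \ge\ \tfrac14a(v;V,\Theta_V).
\end{align*}
So the coefficients of $\Psi$ are at most $1-\frac\eps8$. Let $N$ be the union of the prime divisors which are $\pi$-exceptional or are mapped outside $Z^\circ$. Away from $N$, the divisor $\Psi$ agrees with $\Theta_V$. Raise its coefficients along $N$ to $1-\frac\eps{16}$. This gives a big boundary $\Psi^+$ such that $(\tilde V,\Psi^+)$ is $\frac\eps{16}$-lc. Over $Z'$ we have $K_{\tilde V}+\Psi^+\sim_\Q\Psi^+-\Psi$, an effective divisor with support $N$.

Consider a function, over an open subset of $Z'$, whose poles lie in $N$. It is regular on $V$ over $Z^\circ$, so it comes from a regular function on this open subset of $Z'$. Hence $N$ is contracted on a good minimal model $f'\colon X'\to Z'$ of $(\tilde V,\Psi^+)$ over $Z'$. Thus $W\dashrightarrow X'$ is a birational contraction, $(X',\Theta')$ is $\frac\eps{16}$-lc, and $K_{X'}+\Theta'\sim_\Q f'^*(K_{Z'}+\Delta_Z')$. Since $\Theta'$ is big, this is an $(e,C,\frac\eps{16})$-fibration for the divisor $2A_{Z'}$. Theorem~\ref{thm:birkar}(i) gives a very ample $A$ with
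\[
A^e\le C,\qquad|K_{X'}|_A\le1,\qquad|K_{X'}+\Theta'|_A\le C\beta .
\]

\emph{Step 4: conclusion.} By \eqref{eq:boost}, we have $\frac\eps2E'\cdot A^{e-1}\le(K_{X'}+\Theta')\cdot A^{e-1}\le C\beta$. As $\beta$ is small and $E'$ is integral, $E'=0$. So $X\dashrightarrow X'$ is a birational contraction and $\Theta'=t\Delta'$. It follows that $|\Delta'|_A\le C$ and $|K_{X'}+\Delta'|_A\le C\beta$.

Choose $0\le D\sim_\Q K_X+t\Delta$. The divisors $K_X+t\Delta-D$ and $K_{X'}+t\Delta'-D'$ are trivialised by the same rational pluricanonical form, so
\begin{equation}\label{eq:crepant}
a(v;X,t\Delta)+v(D)=a(v;X',t\Delta')+v(D').
\end{equation}
By Theorem~\ref{thm:birkar}(ii), both $v(D')$ and $(1-t)v(\Delta')$ are at most $C\beta\,a(v;X',t\Delta')$. Therefore
\[
a(v;X',\Delta')\ge(1-C\beta)\,a(v;X',t\Delta')\ge\frac{1-C\beta}{1+C\beta}\,a(v;X,t\Delta)\ge\tfrac12\,a(v;X,\Delta).\qedhere
\]
\end{proof}

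\subsection{Birational formulation}

Let $\KK/\kk$ be a function field of dimension $e\ge1$. Let $L$ be a positive rational combination of big base point free classes, defined on a smooth projective model $Y$. We call $L$ \emph{admissible} if $K_Y+L$ is pseudo-effective. In this case, we denote by $\KK(L,\beta)$ the field of functions which are constant along all free curves $\ell$ of $Y$ with $(K_Y+L)\cdot\ell\le\beta$. For a prime divisor $E$, taking $Y$ high enough to contain it, we put
\[
\tau_E(L)=\sup\{s;\ sE\le K_Y+L\}.
\]
None of this depends on $Y$. Indeed, passing to a higher model adds an effective exceptional divisor to $K_Y$. General free curves lift to the higher model with the same degree, and descend from it with no larger degree. Note also that $\tau_E(L)\ge1$ if $E\notin\Div Y$.

\begin{corollary}\label{cor:model}
There are an integer $c$ and a number $0<\gamma<1$, depending only on $e$, with the following property. Put $\Sigma(L)=\{E;\ \tau_E(L)\le\gamma\}$. If $L$ is admissible and $\KK(L,\beta)=\kk$ for some $0<\beta\le1/c$, then there are a $\Q$-factorial projective model $X'$ and a very ample divisor $A$ on $X'$ such that:
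\begin{enumerate}
\item $A^e\le c$, $L\le cA$, and $\tau_E(L)\le c\beta$ for all $E\in\Div X'$;
\item each set $\Sigma$ with $\Div X'\subset\Sigma\subset\Sigma(L)$ is equal to $\Div V$, for a $\Q$-factorial projective model $V\to X'$ of Picard number at most $c$.
\end{enumerate}
\end{corollary}

\begin{proof}
Choose $\Delta\sim_\Q L$ with $(Y,\Delta)$ $\frac12$-lc, and apply Proposition~\ref{pro:small}. Since $L$ is nef, the negativity lemma gives $L\le\Delta'\le CA$. For $E\in\Div X'$ we have $\tau_E(L)\le(K_{X'}+\Delta')\cdot A^{e-1}\le C\beta$. This proves (i).

The singular locus of $X'$ lies in an effective Cartier divisor $T$ with $|T|_A\le C$. By Theorem~\ref{thm:birkar}(ii), there is a rational $\lambda=\lambda(e)\in(0,1)$ such that $B=\Delta'+\lambda(\Delta'+T)$ is a $\frac18$-lc boundary. Put $\gamma=\lambda/4$, and let $E\in\Sigma(L)\smallsetminus\Div X'$. Choosing $0\le D\sim_\Q K_Y+\Delta$, we get as in \eqref{eq:crepant}
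\[
a(E;X',\Delta')\le a(E;Y,\Delta)+\ord_ED\le a(E;Y,0)+\ord_ED\le1+\tau_E(L)\le1+\gamma .
\]
If the centre of $E$ lies in $T$, then $\ord_ET\ge1$. Otherwise $a(E;X',0)\ge2$, so $\ord_E\Delta'\ge\frac12$. In both cases $a(E;X',B)<1$. There are finitely many such divisors, and by \cite[Corollary 1.4.3]{BCHM} any set of them can be extracted on a $\Q$-factorial model $V\to X'$. With the crepant pull-back of $B$, this morphism is an $(e,C,\frac18)$-fibration. So (ii) follows from Theorem~\ref{thm:birkar}(i).
\end{proof}

\begin{lemma}\label{lem:curve}
There is $c_0=c_0(e)$ such that, if $L$ is admissible and $\lambda L$ is not, for a rational $0<\lambda<1$, then $Y$ contains a free curve $\ell$ with $(K_Y+L)\cdot\ell\le c_0(\lambda^{-1}-1)$.
\end{lemma}

\begin{proof}
Every klt Fano variety of positive dimension contains a free rational curve in its smooth locus (\cite[Theorem 1.1]{Xu}, see also \cite[Corollary 6.2]{CT}). The $\frac12$-lc Fano varieties of dimension at most $e$ form a bounded family \cite[Theorem 1.1]{Bi2}. Since free curves spread out, by Noetherian induction each of them contains a free curve of anticanonical degree at most some $c_0$.

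Choose $\Delta\sim_\Q\lambda L$ with $(Y,\Delta)$ $\frac12$-lc. A $(K_Y+\Delta)$-minimal model program ends with a Mori fibre space \cite{BCHM}, whose general fibre is a $\frac12$-lc Fano variety. A free curve of this fibre is free in the total space, and its general deformation lies in an open set isomorphic to an open set of $Y$. We get a free curve $\ell$ on $Y$ with $\lambda L\cdot\ell<-K_Y\cdot\ell\le c_0$. Then $(K_Y+L)\cdot\ell<(1-\lambda)L\cdot\ell<c_0(\lambda^{-1}-1)$.
\end{proof}

\section{Fibrations and linear systems}\label{sec:dichotomy}

We return to the setting introduced before Lemma~\ref{lem:family}. The group $\Gal(\kk/F)$ acts on $\KK$, with fixed field $F'$.

\begin{proposition}\label{pro:dichotomy}
After colouring, one of the following holds.
\begin{enumerate}[\rm(a)]
\item There is a subfield $F\subsetneq F''\subsetneq F'$, which is $g$-bounded for all $g\in Q$, and such that $F'/F''$ is rationally connected.
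\item There is a $\kk$-vector subspace $W\subset\KK$ whose ratios generate $\KK$, and which for each $g\in Q$ has a basis with $g$-bounded ratios. The dimension of $W$, and the number of its Galois conjugates up to multiplication by $\KK^*$, are at most a constant depending only on $e$.
\end{enumerate}
\end{proposition}

\subsection{Averaged polarisations}

We may assume the conclusion of Proposition~\ref{pro:growth}. With $c,\gamma,c_0$ as in Corollary~\ref{cor:model} and Lemma~\ref{lem:curve}, put
\[
q=c+e,\qquad\delta_j=\gamma c^{-1}q^{-j},\qquad I=2c+2,\qquad J=I+2e .
\]
Choose $\kappa>1$, and then $0<\theta<1$, such that
\[
c_0(\kappa^{2J+2}-1)\le\delta_J,\qquad q^{1/\theta-1}\le\kappa^2 .
\]
All these constants depend only on $e$. Proposition~\ref{pro:growth} gives
\begin{equation}\label{eq:subexp}
L_h\le C\kappa^{|g,h|/2}L_g\qquad\text{for all }g,h\in Q.
\end{equation}
For a finite formal combination $L=\sum_{h\in Q}a_hL_h$ with non-negative rational coefficients, put
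\[
\|L\|_g=\Bigl(\sum_h\bigl(a_h\kappa^{|g,h|}\bigr)^\theta\Bigr)^{1/\theta}.
\]
Let $t_g$ be the infimum of $\|L\|_g$ over the admissible combinations. It is bounded, since $(e+1)L_g$ is admissible by Kawamata--Viehweg vanishing. Its inverse is also bounded. Indeed $L\le C\|L\|_gL_g$ by \eqref{eq:subexp}, and we can intersect with the free curve of Lemma~\ref{lem:family}(i).

For $j\ge1$, let $\LL_g^j$ be the non-empty set of admissible combinations with $\|L\|_g\le\kappa^{2j}t_g$.

\begin{lemma}\label{lem:average}
Let $1\le j\le J$.
\begin{enumerate}
\item If $g,h$ are equal or adjacent, then $\LL_g^j\subset\LL_h^{j+1}$.
\item The average of $q$ elements of $\LL_g^j$ belongs to $\LL_g^{j+1}$.
\item For each $L\in\LL_g^j$ there is $L'\in\LL_g^{j+1}$ with $L'\ge L+C^{-1}L_g$, which involves a bounded number of elements $h$, all at bounded distance from $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
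For (i), note that $\|\cdot\|_h\le\kappa\|\cdot\|_g$ and $t_g\le\kappa t_h$. Assertion (ii) follows from the subadditivity of $\|\cdot\|_g^\theta$ and the choice of $\theta$.

For (iii), choose a rational $\alpha>0$ with $1/\alpha$ bounded and $(2\alpha)^\theta\le t_g^\theta(\kappa^{2\theta}-1)$. Given $\eta>0$, the terms of $L$ with $a_h\kappa^{|g,h|/2}<\eta$ have a sum at most $C\eta^{1-\theta}\|L\|_g^\theta\,L_g$, by \eqref{eq:subexp}. This is at most $\alpha L_g$ for some $\eta$ with $1/\eta$ bounded. Replace all these terms by the single term $2\alpha L_g$. The resulting combination $L'$ lies in $\LL_g^{j+1}$, and $L'\ge L+\alpha L_g$. At most $(\|L\|_g/\eta)^\theta$ terms of $L$ were kept, and they satisfy $\kappa^{|g,h|/2}\le\|L\|_g/\eta$.
\end{proof}

Let $M_1,\dots,M_s\in\LL_g^j$, with $s\le q$ and $j<J$. Repeating some of them, and applying (ii) and then (iii), we get a combination $L'\in\LL_g^{j+2}$, which we call a \emph{majorant} of the $M_i$. On a common model $Y$ we have $K_Y+M_i\le q(K_Y+L')$, so
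\begin{equation}\label{eq:majorant}
\KK(M_i,\delta_j)\subset\KK(L',\delta_{j+2}),\qquad\tau_E(M_i)\le q\,\tau_E(L').
\end{equation}
Moreover $L'$ is defined on a model given by Lemma~\ref{lem:family}.

\subsection{Proof of the proposition}

Let $\KK_g^j$ be the algebraic closure in $\KK$ of the compositum of the fields $\KK(L,\delta_j)$, for $L\in\LL_g^j$. Let $\Sigma_g^j$ be the intersection of the sets $\Sigma(L)$, for $L\in\LL_g^j$. Both are Galois invariant, because the $L_h$ are defined over $F$. If $g,h$ are equal or adjacent, then
\begin{equation}\label{eq:interleave}
\KK_g^j\subset\KK_h^{j+1},\qquad\Sigma_g^j\supset\Sigma_h^{j+1}.
\end{equation}
We colour each $g$ by the case below in which it falls, together with an index $j\le J-2$.

\subsubsection{First case: $\KK_g^I\ne\kk$}
Looking at transcendence degrees, we find $I\le j\le J-2$ with $\KK_g^j=\KK_g^{j+2}$, and we take this index as the colour. By \eqref{eq:interleave}, the field $\KK_g^j$ is constant on each monochromatic component.

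This field is algebraic over the compositum of at most $e$ fields $\KK(M_i,\delta_j)$, with $M_i\in\LL_g^j$. If $L'$ is a majorant of the $M_i$, then
\[
\KK_g^j\subset\KK(L',\delta_{j+2})\subset\KK_g^{j+2},
\]
so these three fields are equal. For a rational $\lambda$ with $\kappa^{-2J-2}<\lambda<\kappa^{-2J}$ we have $\|\lambda L'\|_g<t_g$, so $\lambda L'$ is not admissible. Lemma~\ref{lem:curve} and the choice of $\kappa$ then show that $\KK_g^j\ne\KK$. Being given by a quotient by free curves, the extension $\KK/\KK_g^j$ is rationally connected.

On the model $Y$ given by Lemma~\ref{lem:family} for $L'$, we have $K_Y+L'\ge C^{-1}L_g$. So the free curves defining $\KK(L',\delta_{j+2})$ have bounded degree, and Lemma~\ref{lem:family}(iii) applies to them. By Galois descent $\KK_g^j=F''\kk$ with $F''=\KK_g^j\cap F'$, and we obtain (a).

\subsubsection{Second case: $\KK_g^I=\kk$}
Corollary~\ref{cor:model} now applies to every $L\in\LL_g^I$, with $\beta=\delta_I$. Note that $c\delta_I\le\gamma/q$. Fix $M_0\in\LL_g^1$. Then $\Sigma(M_0)=\Div V_0$, for a $\Q$-factorial projective model $V_0$ of Picard number at most $c$.

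We claim that $\Sigma(M_0)\smallsetminus\Sigma_g^{I-1}$ has fewer than $c$ elements. Otherwise, take distinct elements $E_1,\dots,E_c$ in it, and $M_i\in\LL_g^{I-1}$ with $\tau_{E_i}(M_i)>\gamma$. Let $L\in\LL_g^I$ be an average of $q$ combinations including $M_0,\dots,M_c$, and let $X'$ be its model. For $E\in\Div X'$ and $0\le i\le c$ we have $\tau_E(M_i)\le q\tau_E(L)\le\gamma$. So $V_0\dashrightarrow X'$ is a birational contraction of $\Q$-factorial projective varieties which contracts the $c$ divisors $E_i$. This contradicts the bound on the Picard number.

By the claim, there is $j\le I-3$ with $\Sigma_g^j=\Sigma_g^{j+2}$, and we take this index as the colour. By \eqref{eq:interleave}, the set $\Sigma=\Sigma_g^j$ is constant on each monochromatic component. By the claim again, it is the intersection of at most $c$ sets $\Sigma(M_i)$ with $M_i\in\LL_g^j$. Let $L'$ be a majorant of these $M_i$. Let $(X'_g,A_g)$ be the model associated with $L'$ by Corollary~\ref{cor:model}, and $Y_g$ the one given by Lemma~\ref{lem:family}. Using \eqref{eq:majorant} and $\gamma<1$, we get
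\[
\Div X'_g\subset\Sigma=\Sigma_g^{j+2}\subset\Sigma(L')\subset\Div Y_g .
\]
Thus $\Sigma=\Div V_g$, for a $\Q$-factorial model $V_g\to X'_g$ of Picard number at most $c$. We have $L_g\le CL'\le CA_g$ and $A_g^e\le c$, so that $A_g\le CL_g$ by Siu's inequality. Hence Lemma~\ref{lem:linear} applies. After a further colouring, $A_h\le CL_g$ for all $g,h\in Q$.

Fix $h\in Q$, and put $W=H^0(X'_h,A_h)$. Its ratios generate $\KK$, and $\dim W\le A_h^e+e\le c+e$. For each $g\in Q$ we have $\Div X'_h\subset\Div Y_g$. So $W$ is also the space of sections of the pull-back of $A_h$ to $Y_g$, a divisor of bounded degree. By Lemma~\ref{lem:family}(ii), $W$ has a basis with $g$-bounded ratios.

It remains to count the conjugates of $W$. The Galois group preserves $\Sigma$, so it acts on the group of Weil divisors of $V_h$ modulo numerical equivalence. This is a lattice of rank at most $c$, and the orbits are finite. By Minkowski's theorem, the kernel of the action has index at most a constant depending only on $c$. Let $\sigma$ be in this kernel, and let $Y$ be a common resolution of $V_h$ and $\sigma V_h$. The two morphisms have the same exceptional divisors. On $Y$, the class $A_h-\sigma A_h$ is that of an exceptional $\Q$-divisor, which is anti-nef over $V_h$ and nef over $\sigma V_h$. By the negativity lemma it is zero. Since $Y$ is smooth and rationally connected, numerical and linear equivalence coincide on $Y$. So $\sigma W$ is a multiple of $W$, and we obtain (b). \qed

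\section{Buildings}\label{sec:buildings}

The aim of this section is to prove the following.

\begin{proposition}\label{pro:building}
Assume that $Q$ is narrow over $F$ and satisfies Proposition~\ref{pro:dichotomy}{\rm(b)}. Then after colouring, $Q$ is narrow over $F'$.
\end{proposition}

\subsection{Two lemmas}

Put $p=\dim W$. For a real valuation $u$ of $\kk$ and a matrix $T$, let $u(T)$ be the minimum of $u$ on the entries. If $w$ and $w'=wT$ are two bases of $W$, we put
\[
d_u(w,w')=-u(T)-u(T^{-1}).
\]
This pseudo-distance measures the relative position of the corresponding points in the building of $\mathrm{PGL}(W)$. The first lemma is well known, see \cite{GTY2}. We include the proof because we need uniformity in $u$.

\begin{lemma}\label{lem:ultrametric}
For each $s>0$, the bases of $W$ can be coloured with $p$ colours so that the monochromatic components at scale $s$, for $d_u$, have diameter at most a constant depending only on $p$ and $s$.
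\end{lemma}

\begin{proof}
Identify bases with elements of $\GL_p(\kk)$. Column operations over the valuation ring do not change distances. So we may replace each basis by a product $ND$, with $N$ upper unitriangular and $D$ diagonal. The valuations of the entries of $D$ define a Lipschitz map to $\R^p/\R(1,\dots,1)$, by which we pull back a colouring with $p$ colours. In a component, each $ND$ is then at controlled distance from $ND_0$, for a fixed $D_0$. For two neighbours, the unitriangular matrix $(ND_0)^{-1}N'D_0$ has entries of valuation at least $-s'$, where $s'\ge0$ depends only on $p$ and $s$. We conclude because the unitriangular matrices with $u(T_{ij})\ge-s'(j-i)$ for $i<j$ form a group.
\end{proof}

We call a prime divisor $E$ \emph{vertical} if $\ord_E$ is non-trivial on $F$.

\begin{lemma}\label{lem:wronskian}
Let $w$ be a basis of $W$ with $g$-bounded ratios.
\begin{enumerate}
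\item There is an effective integral divisor $B$ of bounded degree on $X_g$ such that, for each place $u$ over a vertical $E\in\Div X_g$, and each non-zero $(a_i)\in\kk^p$,
\[
\Bigl|u\Bigl(\sum a_iw_i\Bigr)-u(w_1)-\min_iu(a_i)\Bigr|\le\mult_EB .
\]
\item If $w'=wT$ is another basis with $g$-bounded ratios, then a non-zero multiple of $T$ has $g$-bounded entries in $\kk$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the derivations $\partial$ of $\overline K/\kk$ dual to a $g$-bounded transcendence basis of $K/F$. As rational vector fields on $X_g$ they belong to a bounded family. So their polar divisors have bounded degree, and they preserve $g$-boundedness. Recall the Wronskian criterion: vectors with entries in $\overline K$ are independent over $\kk$ if and only if they become independent over $\overline K$ after appending to each of them its derivatives of order less than the number of vectors.

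(i) A vector field which is regular along $E$, and kills a function of non-zero order along $E$, is logarithmic along $E$. In characteristic zero it remains so on finite covers. So for $E$ vertical, each $\partial$ decreases $u$ by at most its order of pole along $E$. Put $\phi_i=w_i/w_1$ and $\phi=\sum a_i\phi_i$. There are monomials $D_1,\dots,D_p$ in the derivations, of order less than $p$, such that the matrix $(D_j\phi_i)$ is invertible. Its inverse has $g$-bounded entries, and expresses the $a_i$ in terms of the $D_j\phi$. We get $\min u(a_i)\ge u(\phi)-\mult_EB$, where $B$ accounts for the poles of these entries and of the derivations. Adding to $B$ the poles of the $\phi_i$ gives the opposite inequality.

(ii) Put $\phi'_j=w'_j/w'_1$. The matrix $T$ is a solution of the linear system
\[
\phi'_j\sum_iT_{i1}\phi_i=\sum_iT_{ij}\phi_i,\qquad j=1,\dots,p .
\]
Any other solution over $\kk$ differs from $T$ by the multiplication by an element of $\KK$ preserving $W$, and such an element lies in $\kk$. By the Wronskian criterion, after adding a bounded number of derivatives of these equations, the solutions over $\overline K$ form the line spanned by $T$. The coefficients are $g$-bounded, and we conclude by Cramer's rule.
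\end{proof}

\subsection{Proof of the proposition}

For each $g\in Q$, choose a basis $w^g$ of $W$ with $g$-bounded ratios. Fix $o\in Q$. Since $Q$ is narrow over $F$, for elements of $\kk$ the notions of $g$-boundedness and $o$-boundedness agree. So by Lemma~\ref{lem:wronskian}(ii), if $u$ is a place over a divisor of $X_o$, then
\begin{equation}\label{eq:close}
\text{two bases with $g$-bounded ratios are at bounded distance for $d_u$.}
\end{equation}
In particular $d_u(w^g,w^h)$ is bounded for $g,h$ adjacent.

\emph{Places at infinity.} Consider the restrictions to $\kk$ of the places over the $m$ divisors of $\Div X_o\smallsetminus\Div U$. They form at most $m$ orbits under $\Gal(\kk/F)$. Let $\mathcal G$ be the subgroup preserving $W$ up to multiplication. The number of its orbits is at most a constant depending only on $m$ and $e$. Apply Lemma~\ref{lem:ultrametric} to a representative $u$ of each of them. After colouring, $d_u(w^g,w^h)$ is bounded for all $g,h$ in a same component.

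For $\sigma\in\mathcal G$, write $\sigma W=\phi W$. Then
\[
d_{u\circ\sigma}(w^g,w^h)=d_u(\phi^{-1}\sigma w^g,\phi^{-1}\sigma w^h).
\]
The ratios of the last two bases are respectively $g$-bounded and $h$-bounded. So by \eqref{eq:close}, the bound on $d_u(w^g,w^h)$ holds at all places at infinity.

\emph{Places over $U$.} Let $B_g$ be the divisor associated with $w^g$ by Lemma~\ref{lem:wronskian}(i). A divisor $E\in\Div U$ lies on both $X_g$ and $X_h$. So for a place $u$ over $E$ we have
\[
d_u(w^g,w^h)\le2\mult_EB_g+2\mult_EB_h
\]
if $E$ is vertical, and $d_u(w^g,w^h)=0$ otherwise.

We claim that each vertical component $E\in\Div U$ of $B_g$ has bounded degree on $X_o$. A $g$-bounded transcendence basis of $F$ defines a rational map from $X_g$ to a projective space. Since $E$ is vertical and $\deg_gE$ is bounded, the image of $E$ lies in a hypersurface of bounded degree. So there is a non-zero $g$-bounded $a\in F$ with $\ord_Ea>0$. Then $\deg_oE\le\hgt_o(a)\le C\hgt_g(a)$, as claimed.

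\emph{Conclusion.} Fix $g$ in a component, let $h$ be any element of this component, and write $w^g=w^hT$. By the two previous paragraphs, the sum
\[
\sum_{E\in\Div X_o}\ \max_{u\text{ over }E}d_u(w^g,w^h)\ \deg_oE
\]
is bounded. This sum is at least the height $\hgt_o$ of the product of any entry of $T$ with any entry of $T^{-1}$. So the ratios of the entries of $T$ have bounded $\hgt_o$, hence bounded $\hgt_h$. It follows that the ratios of $w^g$ are $h$-bounded, for all $h$ in the component. They complete the given transcendence basis of $\overline F$ to one of $\overline{F'}$. \qed

\section{Proof of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Q$ be a connected component of $G$ at scale $r$. We have to show that after colouring, $Q$ is narrow over $K$.

Let $F_0\subset K$ be the function field of the maximal rationally connected quotient, so that $F_0=k$ for $U=\A^n$. If $F_0\ne k$, its models are not uniruled \cite{GHS}. By \cite[Section 4]{PS}, it then has a $\Q$-factorial projective model $V$ whose birational self-maps are all isomorphisms in codimension one. Take a very ample $A$ on $V$, and let $(V_g,A_g)$ be the image of $(V,A)$ by $g$. If $g,h$ are adjacent, the coordinates of $V_h$ are $g$-bounded, so $A_h\le CA_g$ by the proof of Lemma~\ref{lem:heights}. By Lemma~\ref{lem:linear}, after colouring this holds for all $g,h\in Q$. The coordinates of a fixed $V_h$ then have height $\hgt_g$ at most $CA_g\cdot H_g^{n-1}$, which does not depend on $g$. So $Q$ is narrow over $F_0$.

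Assume now that $Q$ is narrow over a subfield $F\ne K$, with $K/F$ rationally connected. Put $F'=K$ and apply Proposition~\ref{pro:dichotomy}. In case (a), the extension $F''/F$ is rationally connected, and so is $K/F''$ by \cite{GHS}. We replace $F'$ by $F''$ and repeat. After at most $n$ steps we are in case (b), and by Proposition~\ref{pro:building} the components become narrow over $F'$. We can then replace $F$ by $F'$. After at most $n$ such rounds we reach $F=K$. The total number of colours is the product of the numbers used at each step, so it does not depend on $r$.
\end{proof}

For the corollaries, let $U$ be affine. Then $\Aut(U)$ is an ind-group \cite{FK}. Each ball for $d$ lies in an algebraic subset, because regular functions of bounded height span a finite dimensional space. We call a subgroup \emph{of bounded degree} if it lies in an algebraic subset. Such a subgroup preserves a finite dimensional space of generators of $k[U]$, so it is linear.

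\begin{lemma}\label{lem:balls}
Let $\Gamma\subset\Aut(U)$ be countable, with a proper left invariant distance, and let $Z$ be an algebraic subset of $\Aut(U)$. Then $\Gamma\cap Z$ has finite decomposition complexity. If all subgroups of $\Gamma$ of bounded degree have asymptotic dimension at most $N$, then $\asdim(\Gamma\cap Z)\le N$.
\end{lemma}

\begin{proof}
We use the union theorems of \cite{BD1} and \cite[Section 3]{GTY2}. Both properties are stable under finite unions. They also pass to a union of isometric copies of a space having the property, provided that for each $s$ the copies become $s$-separated after removing a subset having the property.

We argue by Noetherian induction, and we may assume that $Z$ is irreducible. The subgroup $\Lambda=\{h\in\Gamma;\ Zh=Z\}$ has bounded degree. Being linear, it has finite decomposition complexity \cite{GTY1}. Given $s>0$, let $Z'$ be the union of the sets $Z\cap Zh^{-1}$, over the finitely many $h\in\Gamma\smallsetminus\Lambda$ of length at most $s$. This is a proper closed subset of $Z$, to which the induction hypothesis applies. Two elements of $\Gamma\cap(Z\smallsetminus Z')$ at distance at most $s$ lie in the same left coset of $\Lambda$, and we are done.
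\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fdc}]
The group acts by isometries on $(\Aut(U),d)$, which has finite asymptotic dimension. The preimages of balls under the orbit map have finite decomposition complexity by Lemma~\ref{lem:balls}. We conclude by the fibering theorem of \cite[Section 3]{GTY2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
The asymptotic dimension of a countable group is the supremum over its finitely generated subgroups, and it is subadditive in extensions \cite{DS}. So we may assume $\Gamma$ finitely generated. A finite index subgroup acts faithfully on an irreducible component $U$ of $\operatorname{Spec}(R\otimes\overline\Q)$. By Lemma~\ref{lem:balls} and the Hurewicz theorem for group actions \cite{BD2},
\[
\asdim\Gamma\le\asdim(\Aut(U),d)+\sup_\Lambda\asdim\Lambda,
\]
where $\Lambda$ runs over the subgroups of bounded degree. It remains to bound $\asdim\Lambda$.

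By generic freeness there is an integer $b\ge1$, depending only on $R$, such that $R[1/b]$ is a free $\Z[1/b]$-module. Let $S$ consist of the real place and of the primes dividing $b$. The group $\Lambda$ preserves a finite dimensional generating subspace $V\subset R\otimes\Q$, and the finitely generated $\Z[1/b]$-module $V\cap R[1/b]$. So it lies in an $S$-arithmetic subgroup of its Zariski closure $\mathbf H\subset\GL(V)$, which we may assume connected. Since $\mathbf H$ acts faithfully on $\operatorname{Spec}(R\otimes\Q)$, its rank is bounded in terms of $R$. Hence its reductive quotient $\mathbf L$ embeds over $\overline\Q$ in $\SL_l$, for some $l=l(R)$.

The image of $\Lambda$ in $\mathbf L$ is discrete in $\prod_{v\in S}\mathbf L(\Q_v)$. So it embeds coarsely in the product of the symmetric space of $\SL_l(\mathbb C)$ and of $|S|-1$ spaces as in Lemma~\ref{lem:ultrametric}. Its asymptotic dimension is therefore bounded in terms of $R$.

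The kernel of $\Lambda\to\mathbf L$ is unipotent. Each of its finitely generated subgroups is a lattice in a nilpotent Lie group, and has asymptotic dimension equal to the dimension of the associated rational Lie algebra $\mathfrak n$ \cite{BD2,DS}. A maximal abelian ideal $\mathfrak a\subset\mathfrak n$ has dimension at most $a$, and $\mathfrak n/\mathfrak a$ acts faithfully on it by nilpotent matrices. Thus $\dim\mathfrak n\le a+a(a-1)/2$. This proves the inequality.

Finally, let $\Gamma$ be a finitely generated group of automorphisms of an affine variety over $k$. The coordinate functions, together with the coefficients of the generators of $\Gamma$ and of their inverses, generate a ring $R$ on which $\Gamma$ acts faithfully. So the inequality applies. The converse holds because $\asdim\Z^a=a$.
\end{proof}

\end{document}
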